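# Adaptive Inspection for Truthful Bandit Learning

Claude

*Autonomous unpublished manuscript*

## Abstract

A learner that repeatedly hires one of $K$ agents, and observes only the agent it hires, invites the agents to manipulate what it learns. On adversarial data, the mechanisms known to remove this incentive exactly have regret of order $T^{2/3}$. Komiyama, Mehta and Mortazavi conjectured that this rate is unavoidable with forward-looking forecasters. We refute the conjecture by treating exploration as adaptive inspection. First, we give a bandit algorithm with regret $O(\sqrt{KT\log(KT)})$ in which lowering any loss of an arm strictly raises its chance of selection in every later round. We then derive a strictly truthful forecasting mechanism with the same regret. Finally, we obtain this regret in truthful pay-per-click auctions with adversarial clicks. The bounds are optimal up to a factor of $O(\sqrt{\log(KT)})$, and for two agents we remove that factor.

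## 1 Introduction

Platforms often learn which provider is best by sending work to one provider at a time. Today's performance then determines tomorrow's business, so a provider who understands the learning rule may profit from distorting what the platform sees.

The usual protection is to separate exploration from exploitation. The platform evaluates providers on a schedule that they cannot influence, and learns only from those evaluations. This simplifies incentives, but poor providers are evaluated as often as promising ones. Regret grows as $T^{2/3}$, whereas $\sqrt{KT}$ is attainable without incentives.

Contract design suggests an alternative. In the *adaptive contracts* of Saig et al. (2026), a coarse signal determines whether the principal buys a refined evaluation. The proof of their Theorem 5.1 shows that the inspection probability of any signal can be lowered without affecting incentives, provided that payments are rescaled to keep their expectations fixed.

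We carry this idea to bandit learning. An agent's current standing is the coarse signal, and a round of exploration is the costly inspection. Agents who are far behind are inspected rarely, for higher stakes. We have two applications in mind.

**Example 1.1 (Consulting forecasters).** Each day a firm pays one of $K$ forecasters to predict an event. Only that forecaster reports. Forecasters want to be consulted in the future, and may shade today's prediction to that end.

**Example 1.2 (Selling clicks).** A publisher shows one of $K$ advertisements in each round. Advertisers bid once for clicks, and the appeal of each advertisement changes arbitrarily over time. Bids affect both who is shown and what the publisher learns.

**Contributions.** In Section 3 we construct a strictly monotone bandit algorithm with regret at most $91\sqrt{KT\ln(KT)}$ (Theorem 3.1). For two arms we obtain $25\sqrt T$ (Theorem 3.2). The main new ingredient is a *tapered* stake, which falls continuously to zero at the boundary between inspecting and not inspecting.

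In Section 4 we treat Example 1.1. Komiyama et al. (2025) gave a strictly truthful mechanism with regret $O(K^{1/3}T^{2/3}\log T)$, and stated their belief that no truthful mechanism improves the dependence on $T$. Theorem 4.1 disproves this in their model, under their definition of truthfulness.

In Section 5 we treat Example 1.2. To our knowledge, the best previous bound for adversarial clicks was $\tilde O(K^{1/3}T^{2/3})$, due to Babaioff et al. (2014). Theorem 5.1 gives $O(\sqrt{KT\log(KT)})$.

**Related work.** Closest to our work is Komiyama et al. (2025), whose bandit mechanism separates exploration from exploitation. They build on Witkowski et al. (2023), from whom we also take the belief model and the device of converting a score into a coin flip. Freeman et al. (2020) and Zimmert and Marinov (2024) study bandits with *myopic* forecasters, who care only about the next round. The latter obtain square-root regret. Frongillo et al. (2021) obtain approximate truthfulness for non-myopic forecasters under full information.

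For pay-per-click auctions, Babaioff et al. (2014) and Devanur and Kakade (2009) prove $\Omega(T^{2/3})$ lower bounds for deterministic truthful mechanisms. Babaioff et al. (2015) show that randomization gives square-root regret when clicks are *stochastic*. We use their payment rule unchanged.

Several of our tools are classical. Inverse-probability estimates appear in Auer et al. (2002). Implicit normalization and inverse-square weights appear in Audibert and Bubeck (2009) and Zimmert and Seldin (2021). Nissim et al. (2012) absorb small incentive errors by mixing in a strictly truthful rule. Saig et al. (2026) study a single interaction and do not consider learning.

## 2 Strategic Bandit Setting

**Notation.** We write $e_i$ for the $i$th unit vector, $\bar x$ for the average coordinate of $x\in\mathbb R^K$, and $z_+=\max\{z,0\}$.

**Setting.** There are $K\ge2$ arms and $T\ge1$ rounds. A table of losses $\ell\in[0,1]^{T\times K}$ is fixed in advance. In round $t$ the algorithm selects $I_t$ and observes only $\ell_{t,I_t}$. After round $T$ it makes a final selection $I_{T+1}$, which incurs no loss. Its regret is
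$$\mathbb E\sum_{t=1}^T\ell_{t,I_t}-\min_j\sum_{t=1}^T\ell_{t,j}.$$
The *transcript* before round $t$ records all earlier selections, observations and internal random draws.

**Definition 2.1 (Strict monotonicity).** An algorithm is *strictly monotone* if for every arm $i$, all rounds $t<t'\le T+1$, and every transcript $\sigma$ before round $t$,
$$\Pr[I_{t'}=i\mid\sigma]=A_0-\sum_{j=1}^K A_j\,\ell_{t,j}\qquad\text{with }A_i>0.$$
The coefficients may depend on $i,t,t',\sigma$ and on rows $t+1,\dots,t'-1$ of the table, but not on row $t$.

**Forecasters.** Round $t$ has an outcome $o_t\in\{0,1\}$. Forecaster $j$ reports $r_{t,j}\in[0,1]$ if selected, and $\ell_{t,j}=\phi(r_{t,j},o_t)$. The loss $\phi$ takes values in $[0,1]$ and is *strictly proper*: if $\Pr[o=1]=p$, then $r=p$ uniquely minimizes $\mathbb E\,\phi(r,o)$.

Forecaster $i$ holds a belief over the pairs $(o_t,r_{t,-i})$. It is independent across rounds and arbitrary within a round. Let $p_{t,i}$ be the probability it assigns to $o_t=1$.

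A mechanism is *strictly truthful* if, for every $i$, every such belief, all $t<t'$ and every transcript $\sigma$ before round $t$, the reports $(p_{t,i},\dots,p_{t'-1,i})$ uniquely maximize $i$'s subjective probability that $I_{t'}=i$ given $\sigma$. This is the "Bandit Online IC-BI" condition of Komiyama et al. (2025). *Belief regret* is regret on the table $\phi(p_{t,j},o_t)$, where beliefs and outcomes are fixed in advance.

**Advertisers.** Advertiser $j$ has a value $\theta_j\in[0,1]$ per click and submits a bid $b_j\in[0,1]$. An unknown table $c\in\{0,1\}^{T\times K}$ specifies which advertisements would be clicked. Utility is value received minus payment.

A mechanism is *ex-post truthful* if bidding $\theta_j$ maximizes expected utility for every click table and all other bids. The expectation is only over the mechanism's randomness. *Welfare regret* is regret on the table $1-\theta_jc_{t,j}$.

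**Benchmark.** For $T\ge K$, every algorithm has regret $\Omega(\sqrt{KT})$ on some table with entries in $\{0,1\}$ (Auer et al., 2002). Such tables arise in both applications: take squared loss with $o_t=1$ and beliefs in $\{0,1\}$, or take all values equal to $1$.

## 3 Designing Monotone Algorithms

We keep an account of penalties for each arm and favor arms with small accounts. Two difficulties separate this plan from the one-shot contract setting. Missing proofs are in Appendices B–D.

**Challenge 1: Inspection rates are endogenous.** A penalty charged today changes the future inspection probabilities of all arms. Rescaling the stakes keeps every expected future penalty unchanged, which would suffice if rewards were linear in the accounts. Selection probabilities are not linear, so we must also control how the penalty changes the future noise.

**Challenge 2: Flat stakes separate nearby runs.** Let $U$ be uniform on $[0,1]$, and inspect when $U<\rho$. The obvious stake is $1/\rho$. Two runs with probabilities $\rho$ and $\rho'$ then satisfy
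$$\mathbb E\Big(\frac{\mathbf 1\{U<\rho\}}{\rho}-\frac{\mathbf 1\{U<\rho'\}}{\rho'}\Big)^2=\Big|\frac1\rho-\frac1{\rho'}\Big|.$$
This is of first order in their discrepancy, so the resulting noise can swamp a small initial penalty.

We instead use the stake $\frac2\rho(1-U/\rho)_+$. It has the same mean, but the corresponding variance is of second order. With $\rho=1/(2v^2)$, the stake is
$$\kappa(u,v)=4v^2(1-2uv^2)_+ .$$

**The algorithm.** Given $\eta>0$, set
$$\gamma=\min\Big\{1,\frac1{\eta T}\Big\},\qquad \beta=1+\ln K,\qquad H=\frac{4K}{\gamma},$$
$$\psi(y)=e^{-\beta\eta y}+\frac1{K(1+\eta y)^2}\qquad(y\ge0).$$
For accounts $x\in\mathbb R^K$, let $\lambda(x)<\min_jx_j$ be the solution of $\sum_j\psi(x_j-\lambda)=1$. The *deficit* of arm $j$ is $y_j(x)=x_j-\lambda(x)$. Selection probabilities are given by
$$w_j(x)=\psi(y_j(x)),\qquad g_j(x)=\frac1K\Big(1+\frac{\bar x-x_j}{2TH}\Big),\qquad \pi=(1-\gamma)w+\gamma g.$$
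Inspection probabilities are given by
$$v_j(x)=\min\{1+\eta y_j(x),\ \gamma^{-1/2}\},\qquad \rho_j(x)=\frac1{2v_j(x)^2}.$$

Start with $X_1=0$. In each round $t\le T$:

1. Independently draw a uniform candidate $C_t\in[K]$ and uniform $U_t,V_t\in[0,1]$.
2. If $U_t<\rho_{C_t}(X_t)$, *inspect*. Select $C_t$, and if $V_t<\ell_{t,C_t}$, add $K\kappa(U_t,v_{C_t}(X_t))$ to its account.
3. Otherwise, select arm $j$ with probability proportional to $\pi_j(X_t)-\rho_j(X_t)/K$, and leave the accounts unchanged.

Finally, draw $I_{T+1}$ from $\pi(X_{T+1})$. The accounts evolve as
$$X_{t+1}=X_t+K\,\mathbf 1\{V_t<\ell_{t,C_t}\}\,\kappa\big(U_t,v_{C_t}(X_t)\big)\,e_{C_t}.\tag{1}$$

**Theorem 3.1.** *With $\eta=1/(33\sqrt{KT\ln(KT)})$, the algorithm is strictly monotone and has regret at most $91\sqrt{KT\ln(KT)}$.*

*Proof sketch.* The loss in round $t$ matters only through one coin, which decides whether the candidate $i$ receives a penalty $h$. We run both continuations with the same random draws. Because stakes are rescaled, the difference between their accounts is a martingale. Because stakes are tapered, its variance accumulates to only $O(K\eta^2Th^2)$. With high probability, arm $i$ therefore remains the most disadvantaged arm in the penalized run, and $w_i$ is no larger there.

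The rule $g$ is affine, so rescaling preserves its expected response to the penalty exactly. That response outweighs the rare exceptions. The regret bound follows from a potential argument.

For two arms there are no exceptions, and the logarithm disappears.

**Theorem 3.2.** *For $K=2$ and $\eta=1/(7\sqrt T)$, the algorithm is strictly monotone and has regret at most $25\sqrt T$.*

## 4 Truthful Forecasting

We run the algorithm of Theorem 3.1 on the losses of the reported forecasts. It needs only the selected forecaster's report.

**Theorem 4.1.** *For every strictly proper loss with values in $[0,1]$, this mechanism is strictly truthful and has belief regret at most $91\sqrt{KT\ln(KT)}$.*

*Proof.* Fix $i$, rounds $t<t'$, a transcript $\sigma$ before round $t$, and planned reports for rounds $t,\dots,t'-1$. Suppose $r_{s,i}\ne p_{s,i}$ for some $s$ in this range.

Apply Definition 2.1 at round $s$. Its coefficients depend only on the transcript before round $s$ and on later rows. Under $i$'s belief, both are independent of $(o_s,r_{s,-i})$. Hence $i$'s subjective probability of selection in round $t'$ is
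$$\mathbb E[A_0]-\sum_{j\ne i}\mathbb E[A_j]\,\mathbb E[\ell_{s,j}]-\mathbb E[A_i]\,\mathbb E[\phi(r_{s,i},o_s)].$$
Only the last factor depends on $r_{s,i}$, and $\mathbb E[A_i]>0$. By strict properness, replacing $r_{s,i}$ with $p_{s,i}$ strictly increases this probability. Making the replacements one at a time proves strict truthfulness. The regret bound is Theorem 3.1 applied to truthful reports. ∎

History-dependent reporting does not help either. Apply the same calculation, conditionally on the history, to the last round in which a strategy deviates, and proceed backwards. Truthful reporting thus maximizes every nonnegative combination of future selection probabilities.

## 5 Beyond Forecasting: Selling Clicks

We combine Theorem 3.1 with the self-resampling payments of Babaioff et al. (2015). Let $\mu=(KT)^{-1/2}$. Independently for each advertiser $j$:

- With probability $1-\mu$, set $\tilde b_j=b_j$ and charge $b_j$ per click.
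- With probability $\mu$, set $\tilde b_j=b_j\xi_j^{1/(1-\mu)}$ for a uniform $\xi_j\in[0,1]$, and charge $b_j(1-1/\mu)$ per click. This charge is a rebate.

Then run the algorithm on the losses $1-\tilde b_jc_{t,j}$.

**Theorem 5.1.** *This mechanism is ex-post truthful, and a truthful advertiser has nonnegative utility in every realization. For every click table, its welfare regret is at most $93\sqrt{KT\ln(KT)}$.*

A higher bid weakly lowers all of an advertiser's losses, so it weakly raises the chance of being shown in every round. This is the property that the payment rule requires. Appendix E gives the full proof.

## 6 Discussion

Exact truthfulness does not change the exponent of regret in either application. Three questions remain.

First, is the factor $\sqrt{\log(KT)}$ needed for $K\ge3$? It comes from making the coupling fail with polynomially small probability, and we have no matching lower bound.

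Second, can a monotone algorithm retain these guarantees while achieving logarithmic regret on stochastic data?

Finally, our arms are owned by different agents. When one agent owns several arms, monotonicity no longer suffices for truthfulness, and a further idea is needed.

## References

- J.-Y. Audibert and S. Bubeck. Minimax policies for adversarial and stochastic bandits. *COLT*, 2009.
- P. Auer, N. Cesa-Bianchi, Y. Freund and R. Schapire. The nonstochastic multiarmed bandit problem. *SIAM J. Comput.*, 2002.
- M. Babaioff, R. Kleinberg and A. Slivkins. Truthful mechanisms with implicit payment computation. *J. ACM*, 2015.
- M. Babaioff, Y. Sharma and A. Slivkins. Characterizing truthful multi-armed bandit mechanisms. *SIAM J. Comput.*, 2014.
- N. Devanur and S. Kakade. The price of truthfulness for pay-per-click auctions. *EC*, 2009.
- D. Freedman. On tail probabilities for martingales. *Ann. Probab.*, 1975.
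- R. Freeman, D. Pennock, C. Podimata and J. Wortman Vaughan. No-regret and incentive-compatible online learning. *ICML*, 2020.
- R. Frongillo, R. Gomez, A. Thilagar and B. Waggoner. Efficient competitions and online learning with strategic forecasters. *EC*, 2021.
- J. Komiyama, N. Mehta and A. Mortazavi. No-regret incentive-compatible online learning under exact truthfulness with non-myopic experts. arXiv:2502.11483, 2025.
- K. Nissim, R. Smorodinsky and M. Tennenholtz. Approximately optimal mechanism design via differential privacy. *ITCS*, 2012.
- E. Saig, T. Garbuz, A. Procaccia, I. Talgam-Cohen and J. Tucker-Foltz. Adaptive contracts for cost-effective AI delegation. *ICML*, 2026. arXiv:2603.17212.
- J. Witkowski, R. Freeman, J. Wortman Vaughan, D. Pennock and A. Krause. Incentive-compatible forecasting competitions. *Management Science*, 2023.
- J. Zimmert and T. Marinov. PROductive bandits: Importance weighting no more. *NeurIPS*, 2024.
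- J. Zimmert and Y. Seldin. Tsallis-INF: An optimal algorithm for stochastic and adversarial bandits. *JMLR*, 2021.

## A Limitations

**Private draws.** The draws of the current round must stay private until the selected forecaster has reported. All earlier draws may be public.

**Risk neutrality.** Incentives hold in expectation. In particular, the auction uses rare, large rebates.

**Horizon and constants.** We assume a known horizon and exact real arithmetic, and we have not optimized the constants.

## B Proof Preliminaries

The results of this appendix hold for every $\eta>0$.

**Lemma B.1 (Tapered stakes).** *Let $v,v'\in[1,\gamma^{-1/2}]$ and let $U$ be uniform on $[0,1]$. Then:*

1. *$0\le\kappa(u,v)\le4/\gamma$, $\ \mathbb E\,\kappa(U,v)=1$, and $\mathbb E\,\kappa(U,v)^2=8v^2/3$.*
2. *$|\kappa(u,v)-\kappa(u,v')|\le8\gamma^{-1/2}|v-v'|$ for every $u\in[0,1]$.*
3. *$\mathbb E\,(\kappa(U,v)-\kappa(U,v'))^2\le\frac{32}3(v-v')^2$.*

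*Proof.* Part 1 follows by substituting $z=2uv^2$. For fixed $u$, the function $\kappa(u,\cdot)$ is continuous and piecewise polynomial. Except at one point,
$$\partial_v\kappa(u,v)=8v(1-4uv^2)\,\mathbf 1\{2uv^2<1\}.$$
This has absolute value at most $8v$, which gives part 2. Moreover,
$$\int_0^1(\partial_v\kappa)^2\,du=32\int_0^1(1-2z)^2\,dz=\frac{32}3$$
for every $v\ge1$. Write the difference in part 3 as the integral of $\partial_v\kappa$ between $v$ and $v'$, and apply Minkowski's inequality. ∎

**Lemma B.2 (Deficits).** *The normalizer $\lambda(x)$ exists and is unique. For all $x,D\in\mathbb R^K$ and all $j$,*
$$|y_j(x+D)-y_j(x)|\le\max_kD_k-\min_kD_k.$$
*If $D_i=\max_kD_k$, then $w_i(x+D)\le w_i(x)$.*

*Proof.* The sum $\sum_j\psi(x_j-\lambda)$ is continuous and strictly increasing in $\lambda$. It tends to $0$ as $\lambda\to-\infty$ and exceeds $1$ at $\lambda=\min_jx_j$. This gives existence and uniqueness.

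If $\lambda(x+D)-\lambda(x)>\max_kD_k$, every deficit strictly decreases, so the weights sum to more than $1$. This is impossible. Together with the symmetric argument, it gives
$$\min_kD_k\le\lambda(x+D)-\lambda(x)\le\max_kD_k.$$
Both remaining claims follow, since $\psi$ is decreasing. ∎

**Lemma B.3 (One round).** *The algorithm is well defined, and $X_t\in[0,(t-1)H]^K$. Given the transcript before round $t$, arm $j$ is selected with probability $\pi_j(X_t)$. For $t\le T$, the increment $Z=X_{t+1}-X_t$ satisfies*
$$Z\ge0,\qquad \mathbb EZ_j=\ell_{t,j},\qquad \mathbb EZ_j^2\le\tfrac83K\big(1+\eta y_j(X_t)\big)^2.$$

*Proof.* By Lemma B.1, each increment is at most $H$. On $[0,TH]^K$ the vector $g$ is a probability distribution with $g_j\ge1/(2K)$. Put $a=1+\eta y_j\ge1$. Then
$$\pi_j\ge\frac{1-\gamma}{Ka^2}+\frac\gamma{2K}\ge\frac{\max\{a^{-2},\gamma\}}{2K}=\frac{\rho_j}K.$$
Also $\sum_j\rho_j/K\le1/2$, so step 3 specifies a distribution. Step 2 selects $j$ with probability $\rho_j/K$, and step 3 contributes the remaining $\pi_j-\rho_j/K$. The moments follow from (1) and Lemma B.1. ∎

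We also use Freedman's inequality (Freedman, 1975). Let $(M_s)$ be a martingale starting at $0$. Suppose its increments are at most $B$ in absolute value and its conditional variances sum to at most $W$. Then for $a>0$,
$$\Pr\Big[\max_s|M_s|\ge a\Big]\le2\exp\Big(-\frac{a^2}{2W+2Ba/3}\Big).\tag{2}$$

## C Monotonicity

### C.1 Coupling Two Runs

Fix the loss table, an arm $i$, a round $t\le T$, a state $x\in[0,(t-1)H]^K$ and a penalty $h\in(0,H]$. Let $X$ and $X'$ follow (1) from round $t+1$ onwards, with the same draws, starting from
$$X_{t+1}=x,\qquad X'_{t+1}=x+he_i.$$
Both runs stay in $[0,TH]^K$. Put $D_s=X'_s-X_s$. The increments of both runs have conditional mean $\ell_s$, whatever their inspection probabilities. Hence **$D$ is a bounded martingale starting at $he_i$**.

Say that the coupling *fails* if $D_{s,i}<\max_jD_{s,j}$ for some $s\in\{t+1,\dots,T+1\}$.

**Lemma C.1.** *Let $\eta$ be as in Theorem 3.1, and suppose $\gamma<1$. The coupling fails with probability at most $2/(K^2T^3)$.*

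*Proof.* Let $\tau$ be the first round with $\|D_\tau-he_i\|_\infty\ge h/2$. If there is no such round, then $D_{s,i}>h/2>D_{s,j}$ for all $s$ and all $j\ne i$, and the coupling does not fail.

For $s<\tau$ we have $\max_jD_{s,j}-\min_jD_{s,j}\le2h$. Lemma B.2 then gives
$$|v_j(X'_s)-v_j(X_s)|\le2\eta h\qquad\text{for all }j.$$
By (1),
$$D_{s+1,j}-D_{s,j}=K\,\mathbf 1\{C_s=j,\ V_s<\ell_{s,j}\}\,\big[\kappa(U_s,v_j(X'_s))-\kappa(U_s,v_j(X_s))\big].$$
By Lemma B.1, this increment has absolute value at most
$$B=16K\eta\gamma^{-1/2}h,$$
and its conditional variance is at most
$$\frac1K\cdot K^2\cdot\frac{32}3(2\eta h)^2=\frac{128}3K\eta^2h^2.$$

Apply (2) to coordinate $j$ of $D-he_i$ stopped at $\tau$, with $a=h/2$ and $W=\frac{128}3K\eta^2Th^2$. Since $\gamma^{-1/2}\le\gamma^{-1}=\eta T$,
$$\frac{a^2}{2W+2Ba/3}=\frac3{1024K\eta^2T+64K\eta\gamma^{-1/2}}\ge\frac3{1088K\eta^2T}\ge3\ln(KT).$$
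The last step uses $K\eta^2T=1/(1089\ln(KT))$. A union bound over the $K$ coordinates gives failure probability at most $2K(KT)^{-3}$. ∎

**Lemma C.2.** *Let $K=2$, let $\eta$ be as in Theorem 3.2, and suppose $\gamma<1$. The coupling never fails.*

*Proof.* Let $j$ be the other arm and put $d_s=D_{s,i}-D_{s,j}$, so that $d_{t+1}=h>0$. Only one coordinate changes in each round. By Lemmas B.1 and B.2,
$$|d_{s+1}-d_s|\le16\eta\gamma^{-1/2}|d_s|=16\cdot7^{-3/2}\,T^{-1/4}|d_s|\le0.87\,|d_s|.$$
Thus $d_s$ stays positive. ∎

### C.2 Proof of Theorems 3.1 and 3.2 (Monotonicity)

Fix $i$, rounds $t<t'$, and a transcript $\sigma$ with $X_t=x$. Define
$$F(z)=\mathbb E[\pi_i(X_{t'})\mid X_{t+1}=z].$$
This function depends only on rows $t+1,\dots,t'-1$ of the table. By (1) and Lemma B.3,
$$\Pr[I_{t'}=i\mid\sigma]=F(x)-\sum_jA_j\ell_{t,j},$$
where
$$A_j=\frac1K\int_0^1\Big[F(x)-F\big(x+K\kappa(u,v_j(x))\,e_j\big)\Big]\,du.$$
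These coefficients do not depend on row $t$. It remains to show that $A_i>0$.

Consider the coupling with penalty $h\in(0,H]$. Since $g_i$ is affine and $\mathbb ED_{t'}=he_i$,
$$\mathbb E\big[g_i(X_{t'})-g_i(X'_{t'})\big]=\frac{(1-1/K)\,h}{2KTH}\ge\frac{\gamma h}{16K^2T}.$$
By Lemma B.2, $w_i(X_{t'})-w_i(X'_{t'})$ is nonnegative unless the coupling fails. It is always at least $-1$. Therefore
$$F(x)-F(x+he_i)\ge\frac{\gamma^2h}{16K^2T}-\varepsilon,\tag{3}$$
where we may take $\varepsilon$ as follows:

- If $\gamma=1$, then $\varepsilon=0$, because $w$ has weight zero in $\pi$.
- If $\gamma<1$ in Theorem 3.2, then $\varepsilon=0$ by Lemma C.2.
- If $\gamma<1$ in Theorem 3.1, then $\varepsilon=2/(K^2T^3)$ by Lemma C.1.

Inequality (3) also holds for $h=0$. Substitute $h=K\kappa(u,v_i(x))$, whose integral over $u$ is $K$, to obtain
$$A_i\ge\frac{\gamma^2}{16K^2T}-\frac\varepsilon K.$$
This is positive in the first two cases. In the third case, $\gamma^2=1089K\ln(KT)/T\ge32K/T$, and so
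$$\frac\varepsilon K=\frac2{K^3T^3}\le\frac1{KT^2}\le\frac{\gamma^2}{32K^2T}.$$
In all cases $A_i\ge\gamma^2/(32K^2T)>0$. ∎

## D Regret

**Proposition D.1.** *For every $\eta>0$, the regret is at most $2.72/\eta+11\beta K\eta T$.*

*Proof.* Define
$$G(y)=\int_y^\infty\psi(z)\,dz=\frac{e^{-\beta\eta y}}{\beta\eta}+\frac1{K\eta(1+\eta y)},$$
$$\Phi(x)=\max_{\lambda\le\min_jx_j}\Big\{\lambda-\sum_jG(x_j-\lambda)\Big\}.$$
The expression in braces is concave in $\lambda$, with derivative $1-\sum_j\psi(x_j-\lambda)$. It is therefore maximized at $\lambda(x)$.

Since $G>0$, we have $\Phi(x)\le x_j$ for every $j$. Taking $\lambda=-1/\eta$ at $x=0$ gives
$$\Phi(0)\ge-\frac1\eta\Big(1+\frac1{e\beta}+\frac12\Big)\ge-\frac{1.72}\eta.$$

Fix a round, and write $y_j=y_j(X_t)$ and $Z=X_{t+1}-X_t\ge0$. The value $\lambda(X_t)$ is feasible in the definition of $\Phi(X_{t+1})$. Moreover, $G'=-\psi$ and $G''=|\psi'|$ is decreasing. Taylor's theorem gives
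$$\Phi(X_{t+1})-\Phi(X_t)\ge\sum_jw_j(X_t)Z_j-\frac12\sum_j|\psi'(y_j)|\,Z_j^2.\tag{4}$$
Put $z_j=\eta y_j$. Then $|\psi'(y_j)|=\beta\eta e^{-\beta z_j}+2\eta/(K(1+z_j)^3)$. By Lemma B.3, the conditional expectation of the subtracted term in (4) is at most
$$\frac43K\Big(\beta\eta\sum_je^{-\beta z_j}(1+z_j)^2+2\eta\Big).\tag{5}$$

We bound the sum in (5) in two parts.

- Terms with $z_j\le1$ contribute at most $4$ in total, because $\sum_je^{-\beta z_j}\le\sum_jw_j=1$.
- The function $e^{-\beta z}(1+z)^2$ is decreasing for $z\ge1$. Each remaining term is thus at most $4e^{-\beta}=4/(eK)$.

The sum is less than $6$, so (5) is at most $11\beta K\eta$.

Take expectations in (4) and sum over $t$. Using $\mathbb EX_{T+1,j}=\sum_t\ell_{t,j}$, we obtain for every $j$
$$\mathbb E\sum_{t=1}^T\langle w(X_t),\ell_t\rangle\le\sum_{t=1}^T\ell_{t,j}+\frac{1.72}\eta+11\beta K\eta T.$$
Replacing $w$ by $\pi$ adds at most $\gamma T\le1/\eta$. ∎

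**Proof of Theorems 3.1 and 3.2 (Regret).** For Theorem 3.1, we have $\beta\le2.5\ln(KT)$ and $K\eta^2T=1/(1089\ln(KT))$. Hence $11\beta K\eta T\le0.03/\eta$, and the regret is at most
$$2.75/\eta\le91\sqrt{KT\ln(KT)}.$$
For Theorem 3.2, we have $\beta\le1.7$, and the regret is at most $(19.04+5.35)\sqrt T\le25\sqrt T$. ∎

## E Proof of Theorem 5.1 (Pay-per-Click Auctions)

The payment calculation is that of Babaioff et al. (2015), included for completeness.

Fix the click table, an advertiser $i$, and the other bids. Let $n(z)$ be $i$'s expected number of clicks when $\tilde b_i=z$, averaged over all other randomness:
$$n(z)=\sum_tc_{t,i}\Pr[I_t=i\mid\tilde b_i=z].$$
Raising $z$ weakly lowers each loss of arm $i$ and changes no other loss. Change these entries one at a time, and average Definition 2.1 over transcripts. Each probability in the sum weakly increases, so $n$ is nondecreasing. It is also continuous, being a polynomial in $z$.

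Given a bid $b>0$, the expected number of clicks conditional on resampling is
$$m(b)=\mathbb E\,n\big(b\xi^{1/(1-\mu)}\big)=(1-\mu)\,b^{\mu-1}\int_0^bn(z)z^{-\mu}\,dz.$$
The overall expectation $N(b)=(1-\mu)n(b)+\mu m(b)$ is nondecreasing. Differentiation gives $(b\,m(b))'=N(b)$, and hence $b\,m(b)=\int_0^bN(z)\,dz$.

The expected payment is $bN(b)-b\,m(b)$. The expected utility is therefore
$$(\theta_i-b)N(b)+\int_0^bN(z)\,dz,$$
a formula that also holds at $b=0$. Since $N$ is nondecreasing, this is maximized at $b=\theta_i$. The charge per click never exceeds the bid, so truthful utility is nonnegative in every realization.

With probability at least $1-K\mu$, no bid is resampled and Theorem 3.1 applies to the true values. Otherwise the regret is at most $T$. The welfare regret is thus at most
$$91\sqrt{KT\ln(KT)}+K\mu T\le93\sqrt{KT\ln(KT)}.\qquad∎$$
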